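\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{cleveref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\begin{document}

\title[Branched Covers of Small Degree]{Branched Covers of Projective Space of Small Degree are Weighted Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}


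\subjclass[2020]{Primary 14E20, 14M10, 14J60, 13C40}

\begin{abstract}
By a theorem of Lazarsfeld, a smooth branched cover of projective space of small degree has the same cohomology as projective space in low degrees. We prove the analogue for such covers of Hartshorne's complete intersection conjecture. If $X \to \PP^n$ is a smooth cover of degree $d$ and $n \geq 2(d-1)\log_2 d + 2$, then its Tschirnhausen bundle splits and $X$ is a weighted complete intersection. The bound is optimal up to a logarithmic factor. The proof applies a new splitting criterion for vector bundles to the locus of most degenerate fibers.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$. Barth's theorem says that a smooth subvariety of projective space of small codimension resembles a complete intersection cohomologically, and Hartshorne conjectured that it is one \cite{Hartshorne}. There is a parallel theory for branched covers, in which the degree of the cover takes the place of the codimension. Let
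\[f: X \to \PP^n\]
be a finite morphism of degree $d$ from a smooth connected variety of dimension $n$. Gaffney and Lazarsfeld \cite{GL} showed that $f$ is totally ramified at some point if $d \leq n+1$, and that $X$ is algebraically simply connected if $d \leq n$. Lazarsfeld \cite{Lazarsfeld} then proved that
\[H^i(\PP^n, \CC) \to H^i(X, \CC)\]
is an isomorphism for $i \leq n+1-d$. His proof studies the Tschirnhausen bundle $(f_*\OO_X/\OO_{\PP^n})^*$, which has rank $d-1$.

This leaves the question that corresponds to Hartshorne's conjecture. If $n$ is large compared with $d$, must the Tschirnhausen bundle be a direct sum of line bundles, and must $X$ be a complete intersection in a weighted projective space? For $d = 2$ the answer is clear. For $d = 3$, Lazarsfeld \cite{Lazarsfeld} and Fujita \cite{Fujita} showed that $X$ is a divisor in the total space of a line bundle once $n \geq 4$. We are not aware of an answer for any $d \geq 4$.

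When $f^*\OO(1)$ is very ample, the question is answered by the theorem of Hartshorne and of Barth and Van de Ven that a smooth subvariety of fixed degree and large dimension is a complete intersection (see \cite[Section 3]{Hartshorne}). That theorem depends on the degree bounding the other numerical invariants. For covers it does not, since the branch divisor of a cover of degree $d$ can have arbitrarily large degree. Splitting would also follow from the general expectation that all bundles of a given rank split on $\PP^n$ for large $n$, but to our knowledge this is open even in rank two.

We answer the question for every $d$. For smooth covers the statement is the following.

\begin{theorem}\label{smooth}
Let $X$ be a smooth connected projective variety of dimension $n$, and let $f: X \to \PP^n$ be a finite morphism of degree $d$. Suppose that
\[n \geq 2(d-1)\lfloor \log_2 d \rfloor + 2.\]
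Then $f_*\OO_X$ is a direct sum of line bundles. Moreover, $X$ is a complete intersection of codimension $e \leq \log_2 d$ in a weighted projective space $\PP(1^{n+1}, w_1, \dots, w_e)$, and $f$ is the projection onto the first $n+1$ coordinates.
\end{theorem}

For $d \geq 3$ the second conclusion can fail when $n = d$ (\Cref{incidence}). The bound is therefore optimal up to a factor of order $\log d$. We do not determine the exact threshold.

Smoothness of $X$ enters only through the fact that the fibers of $f$ are complete intersections. \Cref{smooth} is a special case of the next theorem, which also gives a bound linear in $d$ when the fibers have bounded embedding dimension. Write $S = \CC[x_0, \dots, x_n]$ and $\fm = (x_0, \dots, x_n)$.

\begin{theorem}\label{main}
Let $X$ be a local complete intersection scheme of pure dimension $n$, and let $f: X \to \PP^n$ be a finite morphism of degree $d$. Let $e$ be the largest embedding dimension of a local ring of a fiber of $f$, and put
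\[R = \bigoplus_{t \in \mathbb{Z}} H^0(X, f^*\OO(t)).\]
If $n \geq 2e(d-1) + 2$, then the following hold.
\begin{enumerate}
\item The bundle $f_*\OO_X$ is a direct sum of line bundles. Equivalently, $R$ is a free $S$-module.
\item The algebra $R/\fm R$ is isomorphic to the coordinate ring of one of the fibers of $f$.
\item If $X$ is reduced and connected, then
\[R \cong S[y_1, \dots, y_e]/(G_1, \dots, G_e),\]
where the $y_i$ have positive degrees and the $G_i$ form a homogeneous regular sequence.
\end{enumerate}
\end{theorem}

The proof passes to the locus $Z \subset \PP^n$ over which the fiber of $f$ is most degenerate. This locus has codimension at most $e(d-1)$. Along it, the structure group of $f_*\OO_X$ reduces to the automorphism group of a complete intersection algebra, whose identity component is solvable by a theorem of Schulze \cite{Schulze}. So $f_*\OO_X$ has a full flag of subbundles on $Z$. We have no control over the singularities or the equations of $Z$, but the following criterion needs none.

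\begin{theorem}\label{criterion}
Let $Z \subset \PP^n$ be an irreducible closed subvariety with $2\dim Z \geq n+2$, and let $E$ be a vector bundle on $\PP^n$. If $E|_Z$ has a filtration by subbundles whose successive quotients are line bundles, then $E$ is a direct sum of line bundles.
\end{theorem}

Several of the steps have classical models. Looking for the most degenerate fiber is in the spirit of \cite{GL}. The intersection calculation in \Cref{square} is a variant for singular varieties of Hartshorne's proof of Barth's theorem \cite{Hartshorne}. Elencwajg and Forster \cite{EF} detect splitting by comparing the second Chern class with the generic splitting type on lines. We compare it with the Harder--Narasimhan slopes, using the Bogomolov inequality.

In \Cref{prelim} we collect the facts about finite algebras and vector bundles that we use. \Cref{criterion} is proved in \Cref{flags}. In \Cref{maps} we extend it from bundles to maps of bundles, which is needed for part (2) of \Cref{main}. In \Cref{fibers} we construct $Z$ and prove \Cref{main} and \Cref{smooth}. \Cref{examples} discusses the hypotheses.

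\section{Preliminaries}\label{prelim}

Algebras are commutative and unital. A finite-dimensional algebra $B$ is a \emph{complete intersection} if each of its local factors has the form
\begin{equation}\label{presentation}
\CC[[y_1, \dots, y_s]]/(g_1, \dots, g_s), \qquad g_i \in (y_1, \dots, y_s)^2.
\end{equation}
The factor \eqref{presentation} has embedding dimension $s$. Its length is at least the product of the orders of the $g_i$, and so at least $2^s$.

Let $M_d$ be the affine scheme of algebra structures on $\CC^d$. The group $GL_d$ acts on $M_d$, and its orbits correspond to isomorphism classes of algebras. We write $O_B$ for the orbit of $B$. The stabilizer is $\Aut(B)$, with Lie algebra $\Der(B)$, so
\begin{equation}\label{orbitdim}
\dim O_B = d^2 - \dim \Der(B).
\end{equation}
Every orbit in $\overline{O}_B \setminus O_B$ has smaller dimension than $O_B$.

\begin{lemma}\label{codim}
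Let $B$ be a complete intersection of dimension $d$ over $\CC$ whose local factors have embedding dimension at most $e$. Then $M_d$ is smooth along $O_B$, and $O_B$ has codimension at most $e(d-1)$ in $M_d$.
\end{lemma}

\begin{proof}
Flat deformations of \eqref{presentation} over Artinian rings are obtained by lifting the $g_i$ arbitrarily. They are therefore unobstructed, and $M_d$ is smooth along $O_B$. The normal space to $O_B$ is the space $T^1(B)$ of first order deformations of $B$, which is the direct sum of the corresponding spaces for the local factors.

Let $B'$ be a local factor, of length $d'$, presented as in \eqref{presentation}. The Jacobian matrix of the $g_i$ gives an exact sequence
\[0 \to \Der(B') \to (B')^{s} \to (B')^{s} \to T^1(B') \to 0.\]
Hence $\dim T^1(B') = \dim \Der(B') = \dim \Aut(B')$. An automorphism is determined by the images of $y_1, \dots, y_s$, and these lie in the maximal ideal. So $\dim \Aut(B') \leq s(d'-1)$. Summing over the local factors gives the bound.
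\end{proof}

We use the following four known results. The first was conjectured by Halperin.

\begin{theorem}[Schulze \cite{Schulze}; see also \cite{Perepechko}]\label{solvable}
If $B$ is a finite-dimensional complete intersection over $\CC$, then the identity component $\Aut(B)^0$ is solvable.
\end{theorem}

Schulze treats local algebras. The general case follows because $\Aut(B)^0$ is the product of the corresponding groups for the local factors.

\begin{theorem}[Fulton--Hansen \cite{FH}]\label{fultonhansen}
If $Y$ is a complete irreducible variety with $2\dim Y > n$, then every unramified morphism $Y \to \PP^n$ is a closed embedding.
\end{theorem}

In particular, if $Z \subset \PP^n$ is irreducible and $2 \dim Z > n$, then every finite \'etale cover of $Z$ has a section. To see this, apply the theorem to an irreducible component of the cover that dominates $Z$.

\begin{theorem}[Horrocks; see {\cite[Theorem I.2.3.2]{OSS}}]\label{horrocks}
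A vector bundle on $\PP^n$, $n \geq 2$, is a direct sum of line bundles if its restriction to some plane is.
\end{theorem}

For a sheaf $F$ on $\PP^n$ we regard $c_1(F)$ and $\ch_2(F)$ as rational numbers. Stability always means slope stability.

\begin{theorem}[Bando--Siu {\cite[Corollary 3]{BS}}]\label{bogomolov}
Let $F$ be a stable reflexive sheaf of rank $r$ and slope $\mu$ on $\PP^n$, $n \geq 2$. Then $2\ch_2(F) \leq r\mu^2$. If equality holds, then $F$ is locally free and projectively flat.
\end{theorem}

Since $\PP^n$ is simply connected, a projectively flat bundle on it is a direct sum of copies of one line bundle. So in the case of equality, stability forces $F \cong \OO(\mu)$.

\section{Splitting from a Flag on a Subvariety}\label{flags}

In this section and the next, $Z \subset \PP^n$ is an irreducible closed subvariety of dimension $m$, with its reduced structure, and
\[2m \geq n+2.\]
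Note that $m \geq 2$. Let $h$ be the hyperplane class and let $\delta = (h^m)$ be the degree of $Z$. Intersection numbers in parentheses are taken on $Z$. For a line bundle $L$ on $Z$, put
\[a(L) = \frac{(c_1(L)\, h^{m-1})}{\delta}.\]
A \emph{flag} on a vector bundle on $Z$ is a filtration by subbundles whose successive quotients $L_i$ are line bundles. The numbers $a(L_i)$ are the \emph{slopes} of the flag.

Intersect $Z$ with $m-1$ general hyperplanes. By Bertini's theorem the result is an integral curve, and we fix its normalization
\[\nu: C \to Z \subset \PP^n.\]
Then $\deg \nu^*L = \delta\, a(L)$ for every line bundle $L$ on $Z$.

The hypothesis on $m$ is used through the following lemma.

\begin{lemma}\label{square}
For every line bundle $L$ on $Z$ we have $(c_1(L)^2\, h^{m-2}) = \delta\, a(L)^2$.
\end{lemma}

\begin{proof}
Put $\ell = c_1(L)$, and use subscripts for pullbacks along the projections $p_1, p_2$ of $Z \times Z$. The rank $n$ bundle
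\[N = p_1^*\OO(1) \otimes p_2^*T_{\PP^n}(-1)\]
on $Z \times Z$ has a section whose zero scheme is the diagonal, and
\[c_n(N) = \sum_{i=0}^n h_1^i h_2^{n-i}.\]
By the theory of localized top Chern classes \cite[Proposition 14.1]{Fulton}, the class $c_n(N) \cap [Z \times Z]$ is represented by a cycle supported on the diagonal. The bundles $p_1^*L$ and $p_2^*L$ are isomorphic on the diagonal, so
\[(\ell_1 - \ell_2) \sum_{i=0}^n h_1^i h_2^{n-i} \cap [Z \times Z] = 0.\]
Multiply by $\ell_1 h_1^{2m-n-2}$, which is possible because $2m-n-2 \geq 0$, and take degrees. Among the terms containing $\ell_1^2$, only the one with $i = n-m$ can be nonzero. Among those containing $\ell_1\ell_2$, only the one with $i = n-m+1$ can be nonzero. We obtain
\[(\ell^2 h^{m-2})(h^m) - (\ell\, h^{m-1})^2 = 0,\]
which is the claim.
\end{proof}

Next we show that a flag on $Z$ bounds the slopes of subsheaves on all of $\PP^n$.

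\begin{lemma}\label{subsheaf}
Let $E$ be a vector bundle on $\PP^n$ such that $E|_Z$ has a flag with slopes $a_1 \geq \dots \geq a_r$, listed in decreasing order. Then every subsheaf $F \subset E$ of rank $j$ satisfies
\[c_1(F) \leq a_1 + \dots + a_j.\]
\end{lemma}

\begin{proof}
Put $c = c_1(F)$. The inclusion of $F$ gives a nonzero section of $(\wedge^j E)(-c)$. For general $g \in PGL_{n+1}$, this section does not vanish identically on the curve $g\nu(C)$. Hence
\[H^0\big(C, (g\nu)^*(\wedge^j E)(-c)\big) \neq 0\]
for general $g$. By semicontinuity the same holds for $g = 1$. The bundle $\nu^*(\wedge^j E)(-c)$ is filtered by line bundles of degrees $\delta(a_{i_1} + \dots + a_{i_j} - c)$ with $i_1 < \dots < i_j$. At least one of these degrees must be nonnegative.
\end{proof}

We can now prove \Cref{criterion} in a more precise form.

\begin{proposition}\label{precise}
Let $E$ be a vector bundle on $\PP^n$ such that $E|_Z$ has a flag with slopes $a_1, \dots, a_r$. Then the $a_i$ are integers and
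\[E \cong \OO(a_1) \oplus \dots \oplus \OO(a_r).\]
\end{proposition}

\begin{proof}
Number the slopes so that $a_1 \geq \dots \geq a_r$. Restricting the Chern character of $E$ to $Z$ and applying \Cref{square} gives
\begin{equation}\label{chern}
c_1(E) = \sum_i a_i, \qquad 2\ch_2(E) = \sum_i a_i^2.
\end{equation}

Refine the Harder--Narasimhan filtration of $E$ to a filtration whose successive quotients $F_1, \dots, F_k$ are torsion free and stable, with nonincreasing slopes. Let $\mu_1 \geq \dots \geq \mu_r$ be the list in which the slope of each $F_j$ is repeated $\rk F_j$ times. Put
\[D_j = \sum_{i \leq j} (a_i - \mu_i).\]
Then $D_r = 0$ by \eqref{chern}. If $\mu_j > \mu_{j+1}$, then $E$ has a subsheaf of rank $j$ and degree $\mu_1 + \dots + \mu_j$, so $D_j \geq 0$ by \Cref{subsheaf}. Summation by parts now gives
\begin{equation}\label{major}
\sum_i a_i^2 - \sum_i \mu_i^2 = \sum_i (a_i - \mu_i)^2 + 2\sum_{j < r} (\mu_j - \mu_{j+1}) D_j \geq \sum_i (a_i - \mu_i)^2.
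\end{equation}

The Bogomolov inequality gives a bound in the other direction. Each double dual $F_j^{**}$ is stable and reflexive. We have $\ch_2(F_j) \leq \ch_2(F_j^{**})$, with equality exactly when $F_j^{**}/F_j$ is supported in codimension at least three. By \eqref{chern} and \Cref{bogomolov},
\begin{equation}\label{bog}
\sum_i a_i^2 = \sum_j 2\ch_2(F_j) \leq \sum_j 2\ch_2(F_j^{**}) \leq \sum_i \mu_i^2.
\end{equation}

Comparing \eqref{major} with \eqref{bog}, we find that $a_i = \mu_i$ for all $i$ and that equality holds throughout \eqref{bog}. So $k = r$, each $F_j^{**}$ is the line bundle $\OO(a_j)$, and $F_j = F_j^{**}$ outside a closed set of codimension at least three. A general plane $\Pi$ avoids these closed sets. Thus $E|_\Pi$ is an iterated extension of the line bundles $\OO_\Pi(a_j)$. Line bundles on $\Pi$ have no $H^1$, so $E|_\Pi$ is their direct sum. The result follows from \Cref{horrocks}.
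\end{proof}

\section{Constant Parts of Maps of Split Bundles}\label{maps}

A map $\psi: V \to W$ between direct sums of line bundles on $\PP^n$ is given by a matrix of homogeneous forms. Its \emph{constant part} $\psi_0$ is the scalar matrix obtained by reducing modulo $\fm$. In other words, $\psi_0$ is the value of the matrix at the vertex of the affine cone. In general its rank can be smaller than the rank of $\psi$ at every point of $\PP^n$. We show that flags on $Z$ prevent this.

\begin{proposition}\label{constant}
Let $\psi: V \to W$ be a map of vector bundles on $\PP^n$. Suppose that $\psi|_Z$ has constant rank $\rho$, and that its kernel, image and cokernel all have flags. Then $V$ and $W$ are direct sums of line bundles, and $\psi_0$ has rank $\rho$.
\end{proposition}

\begin{proof}
Let $K$, $I$ and $Q$ be the kernel, image and cokernel of $\psi|_Z$. Choose flags on them, with slopes $k_i$, $b_i$ and $q_i$ respectively. These combine to flags on $V|_Z$ and $W|_Z$, so \Cref{precise} gives
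\[V \cong \bigoplus_i \OO(k_i) \oplus \bigoplus_i \OO(b_i), \qquad W \cong \bigoplus_i \OO(b_i) \oplus \bigoplus_i \OO(q_i).\]
For $t \in \mathbb{Z} + \frac12$, let $V_t \subset V$ and $W_t \subset W$ be the sums of the summands of degree greater than $t$. Then $\psi(V_t) \subset W_t$, and $\psi_0$ is the direct sum over $t$ of the induced scalar maps
\begin{equation}\label{graded}
V_t/V_{t+1} \to W_t/W_{t+1}.
\end{equation}

Pull all of these bundles back to $C$, keeping the same names. For a bundle $F$ on $C$, put
\[w_t(F) = \frac{\deg F}{\delta} - t \rk F.\]
This is additive in exact sequences. Suppose that $F$ is a subsheaf of a bundle filtered by line bundles of degrees $\delta c_i$, with $c_i \in \mathbb{Z}$. Then $F$ has a filtration whose $i$-th quotient is either zero or a line bundle of degree at most $\delta c_i$. Therefore
\begin{equation}\label{wbound}
w_t(F) \leq \sum_{c_i > t} (c_i - t),
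\end{equation}
and equality implies that $\rk F = \#\{i : c_i > t\}$.

Consider the exact sequence
\[0 \to V_t \cap K \to V_t \to \psi(V_t) \to 0.\]
The outer terms are subsheaves of $K$ and $I$, while
\[w_t(V_t) = \sum_{k_i > t}(k_i - t) + \sum_{b_i > t}(b_i - t).\]
So equality holds in \eqref{wbound} for both outer terms, and $\psi(V_t)$ has rank $\#\{i : b_i > t\}$. The same argument applies to
\[0 \to W_t \cap I \to W_t \to W_t/(W_t \cap I) \to 0,\]
whose outer terms are subsheaves of $I$ and $Q$. It shows that $W_t \cap I$ also has rank $\#\{i : b_i > t\}$.

Hence the inclusion $\psi(V_t) \subset W_t \cap I$ is an equality at the generic point of $C$. At that point the image of \eqref{graded} is $(W_t \cap I)/(W_{t+1} \cap I)$, which has dimension $\#\{i : b_i = t + \frac12\}$. Summing over $t$ gives $\rk \psi_0 = \rk I = \rho$.
\end{proof}

\section{The Locus of Most Degenerate Fibers}\label{fibers}

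Let $f: X \to \PP^n$ satisfy the hypotheses of \Cref{main}. Since $X$ is Cohen--Macaulay, $f$ is flat, and
\[\cA = f_*\OO_X\]
is a vector bundle of rank $d$ with an algebra structure. Its fiber $\cA_z$ at a point $z$ is the coordinate ring of $f^{-1}(z)$. Each local factor of $\cA_z$ is the quotient of a complete intersection local ring by a system of parameters, so $\cA_z$ is a complete intersection.

Among the algebras $\cA_z$, choose one whose automorphism group has the largest dimension, and call it $B$. Put $G = \Aut(B)^0$.

\begin{proposition}\label{locus}
There are an irreducible closed subvariety $Z \subset \PP^n$ with $2\dim Z \geq n+2$ and a $G$-torsor $P$ on $Z$ such that
\[\cA|_Z \cong P \times^G B\]
as bundles of algebras.
\end{proposition}

\begin{proof}
Let $Z' = \{z \in \PP^n : \cA_z \cong B\}$. A trivialization of $\cA$ on an open set $U$ gives a morphism $\phi: U \to M_d$ with
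\[Z' \cap U = \phi^{-1}(O_B).\]
By the choice of $B$, the image of $\phi$ meets no orbit of smaller dimension than $O_B$. So $\phi^{-1}(O_B) = \phi^{-1}(\overline{O}_B)$, and $Z'$ is closed. By \Cref{codim}, the smooth subvariety $O_B$ is locally defined in $M_d$ by at most $e(d-1)$ equations. The same is then true of $Z'$ in $\PP^n$. Let $Z$ be an irreducible component of the nonempty set $Z'$, with its reduced structure. Then
\[2\dim Z \geq 2n - 2e(d-1) \geq n+2.\]

Since $Z$ is reduced, each $\phi$ restricts to a morphism $Z \cap U \to O_B$. The map $GL_d \to O_B$ is an $\Aut(B)$-torsor, locally trivial in the \'etale topology. It follows that the algebra isomorphisms from $B$ to the fibers of $\cA|_Z$ form an $\Aut(B)$-torsor $P'$ on $Z$. The quotient $P'/G$ is a finite \'etale cover of $Z$, so it has a section by \Cref{fultonhansen}. The preimage of this section in $P'$ is the required $G$-torsor.
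\end{proof}

\begin{proof}[Proof of \Cref{main}]
Let $Z$ and $P$ be as in \Cref{locus}. By \Cref{solvable}, the connected group $G$ is solvable. By the Lie--Kolchin theorem, every finite-dimensional representation of $G$ has a $G$-stable complete flag. So every vector bundle on $Z$ associated to $P$ has a flag. This applies to $\cA|_Z$, and \Cref{precise} gives (1).

We turn to (2). A homogeneous basis of the free $S$-module $R$ defines a morphism $\mathbb{A}^{n+1} \to M_d$. It sends a nonzero vector $v$ to the algebra $\cA_{[v]}$, and it sends the origin to
\[\overline{R} = R/\fm R.\]
Restricting to the line through a point of $Z$ shows that $\overline{R}$ lies in the closure of $O_B$. By \eqref{orbitdim}, to prove that $\overline{R} \cong B$ it suffices to show that
\begin{equation}\label{der}
\dim \Der(\overline{R}) = \dim \Der(B).
\end{equation}

For an algebra $A$, the space $\Der(A)$ is the kernel of the linear map
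\[\psi_A: \Hom(A, A) \to \Hom(A \otimes A, A), \qquad \psi_A(D)(x \otimes y) = D(xy) - xD(y) - D(x)y.\]
The same formula defines a map of vector bundles
\[\psi: \mathcal{H}om(\cA, \cA) \to \mathcal{H}om(\cA \otimes \cA, \cA)\]
on $\PP^n$. Its matrix in the chosen basis of $R$ is built from the structure constants of $R$, so its constant part is $\psi_{\overline{R}}$. Its restriction to $Z$ is the map associated by $P$ to the $G$-equivariant map $\psi_B$. Thus $\psi|_Z$ has constant rank equal to $\rk \psi_B$. Its kernel, image and cokernel are associated to $P$, so they have flags. \Cref{constant} now gives $\rk \psi_{\overline{R}} = \rk \psi_B$. This proves \eqref{der}, and hence (2).

Finally, suppose that $X$ is reduced and connected. Then $R_0 = \CC$ and $R_t = 0$ for $t < 0$. So $\overline{R}$ is a positively graded local algebra, and it is a complete intersection by (2). Choose a minimal homogeneous presentation
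\[\overline{R} = \CC[y_1, \dots, y_s]/(g_1, \dots, g_s),\]
where the $y_i$ have positive degrees. Lifting the $y_i$ to homogeneous elements of $R$ gives a surjection $S[y_1, \dots, y_s] \to R$ by Nakayama's lemma. Let $J$ be its kernel. Since $R$ is free over $S$, we have $J/\fm J = (g_1, \dots, g_s)$. By Nakayama's lemma again, $J$ is generated by homogeneous lifts $G_1, \dots, G_s$ of the $g_i$. These form a regular sequence because $\dim R = n+1$.

We have $s \leq e$ because $\overline{R} \cong B$ is a fiber. We have $e \leq s$ because every fiber is generated by $y_1, \dots, y_s$. So $s = e$, which proves (3).
\end{proof}

\begin{proof}[Proof of \Cref{smooth}]
A local complete intersection algebra of embedding dimension $e$ has length at least $2^e$. So $e \leq \lfloor \log_2 d \rfloor$, and \Cref{main} applies. Since $f^*\OO(1)$ is ample, we have $X = \Proj R$, and the assertion follows from parts (1) and (3) with $w_i = \deg y_i$.
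\end{proof}

The theorem can also be read as a classification of polarized manifolds of small degree, with no very ampleness assumption.

\begin{corollary}
Let $L$ be an ample and globally generated line bundle on a smooth connected projective variety $X$ of dimension $n$, and put $d = (L^n)$. If $n \geq 2(d-1)\lfloor \log_2 d\rfloor + 2$, then the section ring $\bigoplus_{t \geq 0} H^0(X, L^t)$ is a graded complete intersection with at most $\log_2 d$ relations. Moreover, $H^i(X, L^t) = 0$ for $0 < i < n$ and all $t \in \mathbb{Z}$.
\end{corollary}

\begin{proof}
Any $n+1$ general sections of $L$ have no common zero. They define a finite morphism $f: X \to \PP^n$ of degree $d$ with $f^*\OO(1) = L$, to which \Cref{main} applies. The vanishing holds because $f_*\OO_X$ is a direct sum of line bundles.
\end{proof}

\section{Examples}\label{examples}

We first show that $n$ must grow at least linearly with $d$ in \Cref{smooth}. The construction is classical.

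\begin{example}\label{incidence}
Let $n \geq 2$. Let $\Gamma$ be a smooth projective curve, and let $\PP^n$ be a base point free linear system of divisors of degree $d$ on $\Gamma$. The incidence variety
\[X = \{(p, D) \in \Gamma \times \PP^n : p \in D\}\]
is a $\PP^{n-1}$-bundle over $\Gamma$, and the projection $f: X \to \PP^n$ is finite of degree $d$.

If $\Gamma$ is elliptic, such a linear system exists whenever $d \geq n+1$. In this case
\[H^1(\PP^n, f_*\OO_X) = H^1(\Gamma, \OO_\Gamma) \neq 0,\]
so $f_*\OO_X$ does not split.

If $\Gamma = \PP^1$ and $d = n$, then $f_*\OO_X = \OO \oplus \OO(-1)^{n-1}$. Here $R/\fm R$ has Hilbert function $(1, n-1)$, so it is not a complete intersection for $n \geq 3$.
\end{example}

The next two examples concern the other hypotheses.

\begin{example}
Let $E$ be any vector bundle of rank $r$ on $\PP^n$. The algebra $\OO \oplus E$, in which $E$ has square zero, defines a Cohen--Macaulay cover of degree $r+1$. So part (1) of \Cref{main} for all Cohen--Macaulay covers, with any bound on $n$ depending only on $d$, is equivalent to the splitting of all bundles of small rank. The fibers of this cover have automorphism group $GL_r$. The complete intersection hypothesis excludes such fibers through \Cref{solvable}.
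\end{example}

\begin{example}
The inequality in \Cref{criterion} cannot in general be weakened to $2\dim Z \geq n+1$. On a smooth quadric surface $Z \subset \PP^3$, the bundle $T_{\PP^3}|_Z$ has a flag with quotients $\OO(2,0)$, $\OO(0,2)$ and $\OO(2,2)$. But $T_{\PP^3}$ does not split.
\end{example}

We end with the first degree beyond triple covers.

\begin{example}
Let $X \to \PP^n$ be a smooth connected cover of degree $4$, with $n \geq 14$. By \Cref{main}, the algebra $R/\fm R$ is a positively graded complete intersection of length $4$.

If it has one generator, it is $\CC[y]/(y^4)$. Then $X$ is a hypersurface in the total space of a line bundle, given by an equation
\[y^4 + s_1y^3 + s_2y^2 + s_3y + s_4 = 0, \qquad s_i \in \fm.\]

If it has two generators, then the square of its maximal ideal is the socle, and the generators can be chosen so that it is $\CC[y_1, y_2]/(y_1^2, y_2^2)$. Then $X$ lies in the total space of a direct sum of two line bundles, and it is given by two equations
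\[y_i^2 + s_{i0}\,y_1y_2 + s_{i1}\,y_1 + s_{i2}\,y_2 + s_{i3} = 0, \qquad s_{ij} \in \fm, \quad i = 1, 2.\]
\end{example}

\end{document}
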